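\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{example}{Example}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\def\bA{\mathbf A}
\def\bH{\mathbf H}
\def\bT{\mathbf T}
\def\bW{\mathbf W}
\def\bX{\mathbf X}
\def\cN{\mathcal N}
\def\CSP{\mathrm{CSP}}
\def\BCSP{\mathrm{CSP}_{\mathrm B}}
\def\pr{\mathrm{pr}}
\def\red{\mathsf{red}}
\def\lp{\mathsf{loop}}
\def\bPi{\mathbf\Pi^1_1}
\def\bSi{\mathbf\Sigma^1_2}
\let\sse=\subseteq

\title{Borel relational structures: a dichotomy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Borel version of the Constraint Satisfaction Problem (CSP) asks whether a
given Borel structure has a Borel homomorphism to a fixed finite structure.
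Its complexity is measured in the projective hierarchy. We prove a dichotomy
theorem for this problem: for every finite structure it is either $\bPi$ or
$\bSi$-complete. The first case occurs exactly when the ordinary CSP is
decided by a constant number of rounds of singleton arc consistency. This
condition is equivalent to a system of height~1 identities for the
polymorphisms, and it is decidable. The dividing line is not bounded width:
we give a 3-element structure of bounded width whose Borel CSP is
$\bSi$-complete. On the other hand, every structure with a near-unanimity
polymorphism is on the easy side.
\end{abstract}

\section{Introduction}

For a finite relational structure $\bA$, called the \emph{template}, the
problem $\CSP(\bA)$ is to decide whether a given finite structure has a
homomorphism to $\bA$. Feder and Vardi \cite{FV} conjectured that each of
these problems is in P or is NP-complete, and this was proved by Bulatov
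\cite{Bul17} and Zhuk \cite{Zhuk}. Both proofs study the polymorphisms of the
template. Polymorphisms also determine when $\CSP(\bA)$ has \emph{bounded
width}, that is, can be solved by local propagation \cite{BK14,Bul20}. In the
language of \cite{Bul20}, the algebra of polymorphisms has a graph whose edges
are of the unary, semilattice, majority or affine type, and bounded width
means that only semilattice and majority edges occur.

The classification question has a counterpart for infinite instances. Let the
instance be a Borel structure on a standard Borel space, and require the
homomorphism to be Borel. The set $\BCSP(\bA)$ of codes of instances that have
such a homomorphism is always $\bSi$. This class plays the role of NP, and
$\bPi$ plays the role of P. Here the two classes are known to be different,
so hardness results need no assumptions. Borel colouring of graphs, the
subject started by Kechris, Solecki and Todor\v cevi\'c \cite{KST}, is the case
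in which $\bA$ is a complete graph. Borel 2-colourability is $\bPi$, while
Todor\v cevi\'c and Vidny\'anszky \cite{TV} proved that Borel 3-colourability
is $\bSi$-complete.

Thornton \cite{Tho} brought polymorphisms to this setting and began the
classification of all templates. He showed that $\BCSP(\bA)$ is
$\bSi$-complete if $\bA$ has no Taylor polymorphism, and that it is $\bPi$
for templates of width~1 and for some further templates of bounded width,
including those preserved by the dual discriminator. Greb\'{\i}k and
Vidny\'anszky \cite{GV} then proved that Borel systems of linear equations
over a finite field are $\bSi$-complete. Thus the Borel line of tractability
differs from the finite one, and bounded width became its natural candidate.
To our knowledge it was not known whether every template of bounded width is
easy, or whether there is a dichotomy at all. We answer both questions.

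\begin{theorem}\label{the:dichotomy}
For every template $\bA$ the set $\BCSP(\bA)$ is either $\bPi$ or
$\bSi$-complete. It is decidable, given $\bA$, which case holds.
\end{theorem}

The dividing line has several descriptions. One is algorithmic. The
\emph{singleton arc consistency} algorithm works in rounds. In a round it
tests every value of every variable, by fixing this value and running arc
consistency, and then deletes all the values that failed. Kozik \cite{Koz}
proved that this algorithm solves every CSP of bounded width. What matters in
the Borel setting is the number of rounds. Another description is by an
obstruction, a finite configuration of definable relations that we call a
\emph{switch}. Below, $\bA^*$ is the core of $\bA$ expanded by all the
singleton unary relations.

\begin{theorem}\label{the:main}
For a template $\bA$ the following conditions are equivalent:\\[1mm]
(a) $\BCSP(\bA)$ is $\bPi$;\\
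(b) for every real $p$, every $\Delta^1_1(p)$ instance that has a Borel
solution has a $\Delta^1_1(p)$ solution;\\
(c) for some $L$, every finite instance that survives $L$ rounds of singleton
arc consistency has a solution;\\
(d) for some $L$, the polymorphisms of $\bA$ satisfy the system
$\mathcal E_L$ of height~1 identities defined in
Section~\ref{sec:identities};\\
(e) $\bA^*$ has no switch.\\[1mm]
If these conditions fail, then $\BCSP(\bA)$ is $\bSi$-complete, even for
locally countable instances. If, moreover, equality is definable in $\bA^*$,
it is $\bSi$-complete for instances of bounded degree.
\end{theorem}

By (d), the easy templates are closed under all primitive positive
constructions. This is not evident from the definitions, because such
constructions use equality, and contracting equality constraints is not a
Borel operation. Finally, we locate the line with respect to the standard
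classes of templates.

\begin{theorem}\label{the:types}
(1) If $\bA$ has width~1 or a near-unanimity polymorphism, then $\BCSP(\bA)$
is $\bPi$. In particular, this holds if $\bA$ is invariant under a smooth
idempotent algebra with majority edges only.\\[1mm]
(2) If $\bA$ does not have bounded width, then $\BCSP(\bA)$ is
$\bSi$-complete.\\[1mm]
(3) There is a 3-element template of bounded width whose Borel CSP is
$\bSi$-complete. There is also a 4-element one that is invariant under an
algebra with semilattice edges only.
\end{theorem}

The width~1 case of (1) is from \cite{Tho}, and (2) follows from
\cite{Tho,GV}. Our proof of (2) does not use these papers, since it is a
special case of the general hardness argument.

Several ideas come from earlier work. The hardness proof uses a hypergraph
version of the graph $G_0$ of \cite{KST}. Infinite gadgets appear in
\cite{GV}, and the use of dominating sequences together with the
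uniformization theorem of Adams and Kechris \cite{AK} follows \cite{TV}. On the
easy side, the Gandy--Harrington topology is used in the standard way
\cite{HKL}. Descriptions of singleton algorithms by polymorphisms appear in
\cite{CDG,Zhuk25}, and making a map canonical by a Ramsey theorem is a
technique of Bodirsky and Pinsker \cite{BP}. The new points are that
unboundedly many rounds always produce an infinite gadget, and that boundedly
many rounds always produce a finite rule for choosing values.

\section{Preliminaries}

\subsection{Relational structures and the CSP}

We write $[n]=\{1,\dots,n\}$. A template $\bA$ has a finite nonempty universe
$A$ and finitely many relations. An \emph{instance} is a structure $\bX$ of
the same signature, finite or infinite. Its elements are \emph{variables},
the tuples in its relations are \emph{constraints}, and its homomorphisms to
$\bA$ are \emph{solutions}. An instance is \emph{locally countable} if every
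variable occurs in countably many constraints, and has \emph{bounded degree}
if there is a finite bound on this number. A relation
$R\sse Z_1\times\dots\times Z_k$ is \emph{subdirect} if $\pr_iR=Z_i$ for all
$i$.

A relation is \emph{definable} in $\bA$ if it is the set of restrictions of
the solutions of some finite instance to a fixed tuple of pairwise distinct
variables. In other words, it has a primitive positive definition without
equality. To \emph{impose} a definable relation on a tuple of variables means
to add a fresh copy of the defining instance, with its distinguished
variables replaced by this tuple.

A \emph{polymorphism} of $\bA$ is a homomorphism $\bA^n\to\bA$. The
\emph{core} of $\bA$ is a retract of least size. All its endomorphisms are
automorphisms.

\subsection{Singleton arc consistency}

A \emph{family} on an instance $\bX$ is a collection $Z=(Z_x)_{x\in X}$ of
nonempty subsets of $A$ that is arc consistent: for every constraint
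$(x_1,\dots,x_k)\in R^\bX$ the relation $R^\bA\cap\prod_iZ_{x_i}$ is subdirect
in $\prod_iZ_{x_i}$. For any collection of sets $P=(P_x)$ we write $Z\sse P$
if $Z_x\sse P_x$ for all $x$.

A \emph{pattern} over $\bX$ is a finite instance $\bT$ whose incidence
multigraph is a forest, together with a homomorphism $\lambda:\bT\to\bX$. We
call the variables of $\bT$ \emph{vertices}, call $\lambda(u)$ the
\emph{label} of $u$, and call the solutions of $\bT$ \emph{realizations}. A
realization is \emph{within} $P$ if every vertex $u$ gets a value from
$P_{\lambda(u)}$. The next lemma is well known.

\begin{lemma}\label{lem:patterns}
(1) If $Z$ is a family, then every pattern has a realization within $Z$, and
its value at any one vertex $u$ can be chosen arbitrarily in
$Z_{\lambda(u)}$.\\[1mm]
(2) Suppose that every pattern has a realization within $P$. Let $P^\circ_x$
be the set of all $a$ such that, for every pattern and every vertex $u$ of it
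labelled $x$, some realization within $P$ gives $u$ the value $a$. Then
$P^\circ$ is a family, and $P^\circ\sse P$.
\end{lemma}

\begin{proof}
For (1), extend the chosen value one constraint at a time. For (2), choose for
every $a\notin P^\circ_x$ a pattern that excludes $a$, and glue these patterns
at their distinguished vertices. In the resulting pattern every realization
within $P$ gives the common vertex a value from $P^\circ_x$. Hence
$P^\circ_x\ne\emptyset$. Attaching such patterns to the vertices of a single
constraint proves arc consistency.
\end{proof}

For a finite instance put $D^0_x=A$ and
$$
D^{r+1}_x=\{a\mid Z_x=\{a\}\text{ for some family }Z\sse D^r\}.
$$
Thus $D^r_x$ is the set of values left after $r$ rounds of singleton arc
consistency, and $D^{r+1}\sse D^r$. The instance \emph{survives $L$ rounds} if
all the sets $D^L_x$ are nonempty.

\begin{lemma}\label{lem:tests}
(1) $a\in D^{r+1}_x$ if and only if every pattern has a realization with the
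value $a$ at all vertices labelled $x$, and with a value from
$D^r_{\lambda(u)}$ at every other vertex $u$.\\[1mm]
(2) For given $x$ and $r$ it suffices in (1) to consider a single pattern
$\bT^r_x$.\\[1mm]
(3) Every set $D^r_x$ is definable.
\end{lemma}

\begin{proof}
(1) Necessity follows from Lemma~\ref{lem:patterns}(1). Conversely, the
condition for $r$ implies the condition for $r-1$, so $a\in D^r_x$ by
induction. Now apply Lemma~\ref{lem:patterns}(2) with $P_x=\{a\}$ and
$P_v=D^r_v$ for $v\ne x$.

(2) Take the disjoint union of an isolated vertex labelled $x$ and of one
violating pattern for every $a\notin D^{r+1}_x$.

(3) Use induction on $r$. To define $D^{r+1}_x$, identify the vertices of
$\bT^r_x$ labelled $x$, and impose $D^r_{\lambda(u)}$ on every other vertex
$u$.
\end{proof}

The vertices of $\bT^r_x$ labelled $x$ are called its \emph{terminals}, and
the remaining ones its \emph{side vertices}.

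We use two results on bounded width. Recall that $\bA$ has bounded width if
and only if $\bA^*$ does.

\begin{theorem}[\cite{Koz}]\label{the:kozik}
If the template has bounded width, then every finite instance that survives
all rounds of singleton arc consistency has a solution.
\end{theorem}

\begin{theorem}[\cite{BK14,DK}, see {\cite[Section~3]{BK16}}]\label{the:affine}
If $\bA^*$ does not have bounded width, then there are a nontrivial finite
Abelian group $G$, a set $U$ definable in $\bA^*$, and a surjection
$\pi:U\to G$ with the following property. For all integers
$\alpha,\beta,\gamma$ and all $g\in G$ the relation
$\{(x,y,z)\in U^3\mid\alpha\pi(x)+\beta\pi(y)+\gamma\pi(z)=g\}$ is definable
in $\bA^*$.
\end{theorem}

\subsection{Borel instances}

Let $\cN=\omega^\omega$. An instance is \emph{Borel} if its universe is a
Borel subset of $\cN$ and its relations are Borel. Other standard Borel spaces
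are identified with such subsets. We fix a standard coding of Borel sets by
reals, with a $\bPi$ set of codes. Then $\BCSP(\bA)$ is the set of codes of
Borel instances that have a Borel solution, and it is $\bSi$. Completeness is
understood with respect to Borel reductions. If the instances in a
construction are the sections of a single Borel structure, then their codes
can be chosen as a Borel function of the parameter. This will be the case for
all our constructions.

We need the following facts from descriptive set theory.

\begin{itemize}
\item[(F1)] The set of trees $T$ on $\omega\times\omega$ for which there is a
Borel map $f:\cN\to\cN$ with $(x,f(x))\in[T]$ for all $x$ is $\bSi$-complete
\cite{AK}. Here $[T]$ is the set of infinite branches of $T$.
\item[(F2)] If $S$ is a Borel subset of a product of two Polish spaces and
$O$ is open in the second one, then the set of all $x$ such that the section
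$S_x$ is comeager in $O$ is Borel \cite[16.1]{Kec}.
\item[(F3)] The \emph{Gandy--Harrington topology} on $\cN^m$ has the
$\Sigma^1_1$ sets as a basis. It refines the usual topology, and its nonempty
open sets are nonmeager \cite{HKL}. The projections $\cN^m\to\cN$ are
continuous and open for these topologies, so preimages of meager sets are
meager.
\item[(F4)] The $\Delta^1_1$ sets have a $\Pi^1_1$ coding by integers, and
$\Pi^1_1$ is closed under quantification over $\Delta^1_1$ sets. If
$S\sse X\times\omega$ is $\Pi^1_1$, $X$ is $\Delta^1_1$, and all sections
$S_x$ are nonempty, then $S$ contains the graph of a $\Delta^1_1$ function on
$X$. A $\Sigma^1_1$ subset of a $\Pi^1_1$ set is contained in a $\Delta^1_1$
subset of it \cite[Chapter~4]{Mos}.
\item[(F5)] (Second reflection theorem \cite{HMS}.) Let $\Phi(P,Q)$ be a
property of pairs of sets that is $\Pi^1_1$ on $\Sigma^1_1$, is preserved when
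$P$ and $Q$ shrink, and is preserved under increasing countable unions in
$Q$. If $P$ is $\Sigma^1_1$ and $\Phi(P,P^c)$ holds, then $\Phi(P',P'^c)$
holds for some $\Delta^1_1$ set $P'\supseteq P$.
\end{itemize}

Facts (F3)--(F5) hold relative to any real. The next lemma is a local version
of the usual way of adding constants to a core, cf.\ \cite{Tho}.

\begin{lemma}\label{lem:constants}
There is a Borel reduction from $\BCSP(\bA^*)$ to $\BCSP(\bA)$ that preserves
local countability and boundedness of degree.
\end{lemma}

\begin{proof}
A template and its core have the same Borel solvable instances, so assume
that $\bA$ is a core. Given a copy of $\bA$ inside an instance, to make a
variable $u$ a \emph{twin} of $a$ in this copy means to add all the
constraints of the copy with $u$ substituted for $a$. A solution $h$ restricts
to an automorphism $\sigma$ of the copy. Changing the value of $\sigma$ at $a$
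to $h(u)$ gives an endomorphism, hence a bijection. Therefore
$h(u)=\sigma(a)$.

Let $\bX$ be an instance of $\bA^*$. Add a copy $\bA_v$ of $\bA$ for every
variable $v$, and a copy $\bA_c$ for every constraint $c$. If $v$ occurs in
$c$, make each element $a$ of $\bA_c$ a twin of $a$ in $\bA_v$. Replace every
constraint $v\in\{a\}$ by making $v$ a twin of $a$ in $\bA_v$. A Borel
solution of $\bX$ extends to the new instance by the identity on all the
copies. Conversely, let $h$ be a Borel solution of the new instance, and let
$\sigma_v$ be its restriction to $\bA_v$. Variables that share a constraint
have the same $\sigma_v$, and so $v\mapsto\sigma_v^{-1}(h(v))$ is a Borel
solution of $\bX$.
\end{proof}

\section{Switches}

\subsection{Definition and examples}

Let $Q\sse(A^e)^k\times(A^d)^m$. We call its first $k$ arguments
\emph{terminals} and the last $m$ \emph{inputs}. For $P\sse A^d$ put
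\begin{eqnarray*}
Q[P]&=&\{(y_1,\dots,y_k)\mid(y_1,\dots,y_k,w_1,\dots,w_m)\in Q
\text{ for some }w_1,\dots,w_m\in P\},\\
\lp(P)&=&\{y\in A^e\mid(y,\dots,y)\in Q[P]\}.
\end{eqnarray*}

\begin{defin}\rm
A \emph{switch} in $\bA$ consists of sets $\emptyset\ne C\subsetneq B\sse A^d$
and relations $R\sse A^d\times A^e$ and $Q\sse(A^e)^k\times(A^d)^m$, such that
$C$, $R$, $Q$ are definable and the following conditions hold.
\begin{itemize}
\item[(S1)] A tuple $z\in A^d$ belongs to $C$ if and only if $(z,y)\in R$ for
some $y\in\lp(C)$.
\item[(S2)] For every $z\in B$ there is a nonempty set $Y\sse\lp(B)$ such that
$\{z\}\times Y\sse R$ and $Q[C]\cap Y^k$ is subdirect in $Y^k$.
\end{itemize}
\end{defin}

Suppose that $z\in B-C$. With inputs in $C$, the relation $Q$ can be satisfied
inside $Y$ on any tree, but it has no constant tuple there. Allowing inputs
from $B$ switches this obstruction off. Note that $k\ge2$.

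\begin{example}\label{exa:hard}\rm
For $p\in\{2,3\}$ let $\bH_p$ have the universe $\{*\}\cup\mathbb Z_p$, all the
singleton unary relations, and the ternary relation
$$
Q=\{(*,*,w)\mid w\text{ arbitrary}\}\cup
\{(u,v,w)\mid u,v\in\mathbb Z_p,\text{ and }v=u+1\text{ or }w\ne*\}.
$$
Take $d=e=m=1$, $k=2$, $C=\{*\}$, let $B$ be the whole universe, and let
$R=\pr_{1,2}Q=\{(*,*)\}\cup\mathbb Z_p^2$. Then $\lp(C)=\{*\}$ and $\lp(B)=B$,
which gives (S1). In (S2) take $Y=\{*\}$ for $z=*$, and $Y=\mathbb Z_p$
otherwise. Thus $\bH_p$ has a switch.
\end{example}

\begin{lemma}\label{lem:affine-switch}
If $\bA^*$ does not have bounded width, then it has a switch.
\end{lemma}

\begin{proof}
Take $G,U,\pi$ from Theorem~\ref{the:affine}. Let $d=1$, $B=U$,
$C=\pi^{-1}(0)$, and $e=2$. Let $R$ consist of all $(z,(y,y'))$ with entries
in $U$ and $\pi(z)=\pi(y)+\pi(y')$. The relation $Q$ has six terminals
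$(y_i,y'_i)\in U^2$ and two inputs $w,w'\in U$, and is given by
$$
\pi(y_1)+\pi(y_2)-\pi(y_3)=\pi(w),\qquad
\pi(y'_4)+\pi(y'_5)-\pi(y'_6)=\pi(w').
$$
Each equation splits into two equations in three variables, so $Q$ is
definable. We have $\lp(C)=C^2$ and $\lp(B)=U^2$, which gives (S1). For
$z\in U$ let $Y$ be the set of all pairs related to $z$ by $R$. Each of
$\pi(y)$ and $\pi(y')$ takes all values of $G$ on $Y$, and the two equations
involve different terminals. Therefore $Q[C]\cap Y^6$ is subdirect in $Y^6$.
\end{proof}

\subsection{Unboundedly many rounds give a switch}

\begin{prop}\label{pro:rounds-switch}
If condition (c) of Theorem~\ref{the:main} fails for $\bA$, then $\bA^*$ has a
switch.
\end{prop}

\begin{proof}
A retraction onto the core maps families to families. Hence, for every $L$,
there is a finite instance of $\bA^*$ that survives $L$ rounds and has no
solution. From now on the template is $\bA^*$, and $A$ is its universe. By
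Lemma~\ref{lem:affine-switch} we may assume that it has bounded width.

Call $(D^r_x,D^{r+1}_x)$ the \emph{profile} of $x$ at time $r$. A pair of sets
$\tau=(B_\tau,C_\tau)$ with $C_\tau\ne\emptyset$ is \emph{recurrent} if it
occurs as a profile, in some finite instances, at arbitrarily late times.
There are only finitely many pairs of subsets of $A$. So there is $r_0$ such
that every profile at a time $r\ge r_0$ with a nonempty second entry is
recurrent.

Some recurrent pair has $B_\tau\ne C_\tau$. Indeed, take an unsolvable
instance that survives $r_0+1$ rounds. If $D^{r_0}=D^{r_0+1}$, then it
survives all rounds, contrary to Theorem~\ref{the:kozik}.

\smallskip\noindent
{\sc A gadget for one recurrent pair.}
Fix a recurrent pair $\tau$. Choose a finite instance, a variable $x$, and
$r>r_0$ such that $B_\tau=D^{r+1}_x$ and $C_\tau=D^{r+2}_x$. Since
$C_\tau\ne\emptyset$, all the sets $D^{r+1}_v$ are nonempty. Therefore the
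profile $(D^{r-1}_v,D^r_v)$ of every variable $v$ is recurrent.

Let $S$ be the set of side vertices of $\bT^{r+1}_x$. Identify all the
terminals of this pattern into one variable. The resulting instance defines a
relation $R_\tau\sse A\times A^S$.

Next, take the disjoint union $\bT$ of patterns $\bT^r_{\lambda(u)}$, one for
each $u\in S$. Make every terminal of the pattern belonging to $u$ the
$u$-coordinate of its own $S$-tuple of variables, whose other coordinates are
new and unconstrained. These tuples are the terminals of a definable relation
$Q_\tau$. Its inputs are the side vertices of the patterns
$\bT^r_{\lambda(u)}$. An input labelled $v$ is assigned the recurrent pair
$(D^{r-1}_v,D^r_v)$ as its \emph{type}. Let $Q^-_\tau$ be the relation on the
terminals obtained by letting each input range over the smaller set of its
type. Let $Q^+_\tau$ be defined in the same way with the larger sets. By
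Lemma~\ref{lem:tests}, for $y\in A^S$ we have:
\begin{itemize}
\item[(i)] $(y,\dots,y)\in Q^-_\tau$ if and only if
$y_u\in D^{r+1}_{\lambda(u)}$ for all $u\in S$;
\item[(ii)] if $y_u\in D^r_{\lambda(u)}$ for all $u\in S$, then
$(y,\dots,y)\in Q^+_\tau$.
\end{itemize}
By (i) and the choice of $\bT^{r+1}_x$,
\begin{equation}\label{eq:one}
a\in C_\tau\iff\text{there is $y$ with $(a,y)\in R_\tau$ and
$(y,\dots,y)\in Q^-_\tau$.}
\end{equation}

Now let $a\in B_\tau$. There is a family $Z\sse D^r$ with $Z_x=\{a\}$. Put
$$
Y_{\tau,a}=\{y\in A^S\mid(a,y)\in R_\tau\text{ and }
y_u\in Z_{\lambda(u)}\text{ for all }u\in S\}.
$$
A realization of $\bT^{r+1}_x$ within $Z$ gives the value $a$ to all the
terminals. So, by Lemma~\ref{lem:patterns}(1), the set $Y_{\tau,a}$ is
nonempty, and its projection to each $u\in S$ is all of $Z_{\lambda(u)}$. By
(ii), $(y,\dots,y)\in Q^+_\tau$ for every $y\in Y_{\tau,a}$.

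We claim that the restriction of $Q^-_\tau$ to $Y_{\tau,a}$ is subdirect.
Assign some $y\in Y_{\tau,a}$ to one terminal of $Q_\tau$. This prescribes a
value at a single vertex of $\bT$. Extend it to a realization of $\bT$ within
$Z$. As $Z\sse D^r$, every input gets a value in the smaller set of its type.
Each of the other terminals of $Q_\tau$ now has a value at one coordinate $u$,
and this value lies in $Z_{\lambda(u)}$. Hence it can be completed to a tuple
from $Y_{\tau,a}$. The claim follows.

\smallskip\noindent
{\sc The product of the gadgets.}
Let $B=\prod_\tau B_\tau$ and $C=\prod_\tau C_\tau$, where $\tau$ ranges over
the recurrent pairs. Then $\emptyset\ne C\subsetneq B$, and $C$ is definable by
Lemma~\ref{lem:tests}(3). Let $R$ relate $z=(z_\tau)$ to $y=(y_\tau)$ if
$(z_\tau,y_\tau)\in R_\tau$ for all $\tau$. Let $Q$ be the conjunction of the
relations $Q_\tau$ on disjoint sets of variables, padded with new
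unconstrained variables as follows. Each terminal of $Q_\tau$ becomes the
$\tau$-component of its own tuple of the same shape as $y$. Each input of type
$\tau'$ becomes the $\tau'$-coordinate of its own tuple of the same shape as
$z$.

Since all the sets $C_\tau$ are nonempty, $Q[C]$ is the conjunction of the
relations $Q^-_\tau$, and $Q[B]$ is the conjunction of the relations
$Q^+_\tau$. Thus (S1) follows from (\ref{eq:one}), and (S2) holds with
$Y=\prod_\tau Y_{\tau,z_\tau}$.
\end{proof}

\section{Templates with a switch: hardness}

In this section we fix a switch $C,B,R,Q$ in $\bA^*$. Let
$K=\{0,\dots,k-1\}$. Choose words $t_n\in K^n$, $n\in\omega$, so that every
finite word over $K$ is a prefix of some $t_n$. Concatenation of words is
written as juxtaposition. We start with a simple lemma.

\begin{lemma}\label{lem:colouring}
Let $Y\ne\emptyset$, and let $Q'\sse Y^k$ be subdirect. For every $N$ there is
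a map $g:K^N\to Y$ such that
$$
\bigl(g(t_n0u),\ g(t_n1u),\ \dots,\ g(t_n(k-1)u)\bigr)\in Q'
\qquad\text{for all $n<N$ and $u\in K^{N-n-1}$.}
$$
\end{lemma}

\begin{proof}
We show by induction on $N$ that, in addition, the value of $g$ at one word can
be prescribed. The case $N=0$ is trivial. The set $K^{N+1}$ splits into $k$
copies of $K^N$ according to the last letter. The only condition that involves
different copies is the one on the words $t_N0,\dots,t_N(k-1)$, and it
involves one word from each copy. Define $g$ on the copy that contains the
prescribed word. Extend its value at the relevant word to a tuple from $Q'$.
Then apply the induction hypothesis to each of the other copies.
\end{proof}

\begin{theorem}\label{the:hard}
If $\bA^*$ has a switch, then $\BCSP(\bA)$ is $\bSi$-complete, even for
locally countable instances. If equality is definable in $\bA^*$, the same is
true for instances of bounded degree.
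\end{theorem}

\begin{proof}
By Lemma~\ref{lem:constants} it suffices to reduce the problem from (F1) to
$\BCSP(\bA^*)$. Let $T$ be a tree on $\omega\times\omega$. For $x\in\cN$ let
$S_x$ be the set of all finite sequences $(n_0,\dots,n_{i-1})$ for which there
are $n'_0\le n_0,\dots,n'_{i-1}\le n_{i-1}$ with
$(x|i,(n'_0,\dots,n'_{i-1}))\in T$.

\smallskip\noindent
{\sc The instance.}
An \emph{address} is a finite sequence
$s=((n_0,j_0),\dots,(n_{i-1},j_{i-1}))$ of elements of $\omega\times[m]$. We
write $|s|=i$ and $\bar s=(n_0,\dots,n_{i-1})$. Let $\Omega=(K^\omega)^\omega$
with the product topology. Its points are written as
$\theta=(\theta_0,\theta_1,\dots)$. For all $x\in\cN$, all addresses $s$, and
all $\theta\in\Omega$ introduce a $d$-tuple $z(x,s,\theta)$ and an $e$-tuple
$y(x,s,\theta)$ of variables. Fix $b\in B-C$, and impose the following
relations.
\begin{itemize}
\item[(C1)] $z(x,\emptyset,\theta)=b$.
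\item[(C2)] $z(x,s,\theta)\in C$ whenever $\bar s\notin S_x$.
\item[(C3)] $(z(x,s,\theta),y(x,s,\theta))\in R$.
\item[(C4)] Let $i=|s|$, and suppose that $\theta_i$ begins with $t_n0$. Let
$\theta^l$, for $l\in K$, be obtained from $\theta$ by changing the letter
that follows $t_n$ in $\theta_i$ to $l$. Impose $Q$ with the terminals
$y(x,s,\theta^0),\dots,y(x,s,\theta^{k-1})$ and the inputs
$z(x,s(n,1),\theta),\dots,z(x,s(n,m),\theta)$. We call this a constraint of
\emph{level}~$n$.
\end{itemize}
The resulting instance $\bX_T$ is Borel uniformly in $T$. Only the variables in
the tuples $y(x,s,\theta)$ can have unbounded degree, and such a tuple occurs
in at most one constraint (C4) of each level. So $\bX_T$ is locally countable.
If equality is definable, replace each tuple $y(x,s,\theta)$ by an infinite
sequence of copies, consecutive ones being equal, and use the $n$th copy at
level $n$. This gives an equivalent instance of bounded degree.

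It remains to show that $\bX_T$ has a Borel solution if and only if there is a
Borel map $f$ with $(x,f(x))\in[T]$ for all $x$. Below we use the same
notation for variables and for their values.

\smallskip\noindent
{\sc From a map $f$ to a solution.}
Call an address $s$ \emph{high for $x$} if $n_l\ge f(x)(l)$ for all $l<|s|$. In
this case $\bar s\in S_x$. We define the values by recursion on $i=|s|$ and
maintain the following invariant:
\begin{quote}
$z(x,s,\theta)$ belongs to $B$, it belongs to $C$ unless $s$ is high for $x$,
and it does not depend on $\theta_i,\theta_{i+1},\dots$
\end{quote}
The invariant implies (C2). For $i=0$ use (C1). Suppose that
$z=z(x,s,\theta)$ is defined. Note that it is the same for all the points
$\theta^l$ in (C4).

If $z\in C$, use (S1) to choose $y\in\lp(C)$ with $(z,y)\in R$, and put
$y(x,s,\theta)=y$. Then every constraint (C4) at the address $s$ has equal
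terminals, and we satisfy it with inputs from $C$.

If $z\notin C$, then $s$ is high for $x$. Put $N=f(x)(i)$. Take the set $Y$
given by (S2) for $z$, and the map $g$ given by Lemma~\ref{lem:colouring} for
$Q[C]\cap Y^k$ and $N$. Put $y(x,s,\theta)=g(\theta_i|N)$. Then (C3) holds. If
$n<N$, the terminals of a constraint of level $n$ form a tuple from $Q[C]$,
and we choose its inputs in $C$. If $n\ge N$, the terminals are all equal to
one element of $Y\sse\lp(B)$, and we choose the inputs in $B$. In the latter
case the addresses $s(n,j)$ are high for $x$.

A tuple $z(x,s(n,j),\theta)$ is an input of at most one constraint (C4). If it
is not an input of any, give it a fixed value from $C$. All the choices are
made from finite sets, and we always take the first suitable option. The same
rule gives values to the auxiliary variables in the definitions of $C$, $R$,
$Q$. Then the new inputs depend only on $x$, $s$, $n$, $j$ and
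$\theta_0,\dots,\theta_i$. So the invariant is preserved, and the solution is
Borel.

\smallskip\noindent
{\sc From a solution to a map $f$.}
Fix a Borel solution. A \emph{box} is a nonempty open subset of $\Omega$ given
by prescribing finite prefixes of finitely many of the $\theta_l$. Call a pair
$(s,O)$, where $O$ is a box, \emph{live for $x$} if $z(x,s,\theta)\notin C$ for
comeager many $\theta\in O$. By (C1) the pair $(\emptyset,\Omega)$ is live. By
(C2) a live pair has $\bar s\in S_x$.

We claim that if $(s,O)$ is live for $x$, then so is some pair $(s(n,j),O')$.
The map $\theta\mapsto y(x,s,\theta)$ is Borel and takes finitely many values.
So, after shrinking $O$, we may assume that it has a fixed value $y$ for
comeager many $\theta\in O$. By (C3) there is $z\notin C$ with $(z,y)\in R$.
Hence $y\notin\lp(C)$ by (S1). Let $i=|s|$. Choose $n$ so that $t_n$ extends
the prefix of $\theta_i$ prescribed by $O$. Let $O''$ be the box of all
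$\theta\in O$ such that $\theta_i$ begins with $t_n0$. Each of the maps
$\theta\mapsto\theta^l$ is a homeomorphism from $O''$ onto an open subset of
$O$. Therefore, for comeager many $\theta\in O''$, all the terminals in (C4)
are equal to $y$, and then one of the inputs lies outside $C$. So for some $j$
we have $z(x,s(n,j),\theta)\notin C$ on a nonmeager Borel set. This set is
comeager in some box $O'$, and the claim follows.

There are countably many pairs $(s,O)$, and by (F2) the set of all $x$ for
which a given pair is live is Borel. Start with $(\emptyset,\Omega)$, and
always pass to the first live pair whose address is longer by one entry and
extends the current one. This yields a Borel map $x\mapsto\nu_x\in\cN$ such
that all the prefixes of $\nu_x$ belong to $S_x$. By K\"onig's lemma the
compact set
$$
\{\nu\in\cN\mid\nu(l)\le\nu_x(l)\text{ for all $l$, and }(x,\nu)\in[T]\}
$$
is nonempty. Let $f(x)$ be its lexicographically least element. The set
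contains an element with a given prefix if and only if this prefix has
extensions of all finite lengths that satisfy the two conditions. This is a
Borel property of $x$, so $f$ is Borel.
\end{proof}

\section{Boundedly many rounds: effective solutions}

\subsection{The identities}\label{sec:identities}

Fix $L$. A \emph{letter} over a finite set $S$ is a pair $(r,Z)$ with
$0\le r\le L$ and $\emptyset\ne Z\sse S$. We call $r$ its \emph{rank}. A finite
or infinite word in these letters is \emph{complete} if
\begin{itemize}
\item it contains a letter of rank $L$, and
\item together with a letter $(r+1,Z)$ it contains the letter $(r,\{a\})$ for
every $a\in Z$.
\end{itemize}
Let $\red(w)$ be the word obtained from $w$ by keeping only the first
occurrence of each letter. Let $M_L(S)$ be the finite set of complete words
without repeated letters.

A map $\pi:S\to S'$ acts on letters by $(r,Z)\mapsto(r,\pi(Z))$, and it sends a
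complete word $w$ to a complete word $\pi(w)$. Put $\pi_*w=\red(\pi(w))$. Then
$\pi_*\red(w)=\pi_*w$ and $(\pi'\circ\pi)_*=\pi'_*\circ\pi_*$.

The system $\mathcal E_L$ has an $n$-ary symbol $f_w$ for every $n$ and every
$w\in M_L([n])$. It consists of the identities
$$
f_w(x_{\pi(1)},\dots,x_{\pi(n)})=f_{\pi_*w}(x_1,\dots,x_{n'})
\qquad\text{for all }\pi:[n]\to[n'].
$$
Call a map $F:M_L(A)\to A$ a \emph{rule} if
$$
\bigl(F((\pr_1)_*w),\dots,F((\pr_k)_*w)\bigr)\in R^\bA
$$
for every $k$-ary relation $R^\bA$ of the template and every $w\in M_L(R^\bA)$.
The next lemma is an instance of the free structure construction of
\cite{BBKO}.

\begin{lemma}\label{lem:rule}
The polymorphisms of $\bA$ satisfy $\mathcal E_L$ if and only if there is a
rule $F:M_L(A)\to A$.
\end{lemma}

\begin{proof}
Given $F$, put $f_w(\mathbf a)=F(\mathbf a_*w)$, where a tuple $\mathbf a$ is
viewed as a map $[n]\to A$. These operations are polymorphisms because $F$ is a
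rule, and they satisfy the identities because
$(\mathbf a\circ\pi)_*=\mathbf a_*\circ\pi_*$. Conversely, identify $A$ with
$[n]$ and put $F(w)=f_w(1,\dots,n)$. Let $w\in M_L(R^\bA)$, where we identify
$R^\bA$ with an initial segment of integers as well. By the identities, the
tuple in the definition of a rule is the result of applying $f_w$ to the list
of all tuples of $R^\bA$. So it belongs to $R^\bA$.
\end{proof}

A surjection $\rho:[N]\to[m]$ is \emph{rigid} if
$\min\rho^{-1}(1)<\dots<\min\rho^{-1}(m)$. We use the theorem of Graham and
Rothschild \cite{GR}: for all $l\le m$ and $q$ there is $N$ such that, for
every $q$-colouring of the rigid surjections $[N]\to[l]$, there is a rigid
surjection $\rho:[N]\to[m]$ for which all the maps $\sigma\circ\rho$, with
$\sigma:[m]\to[l]$ rigid, have the same colour. By repeated application this
can be achieved for all $l\le m$ at once.

\begin{prop}\label{pro:ramsey}
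If every finite instance that survives $L$ rounds has a solution, then there
is a rule $F:M_L(A)\to A$.
\end{prop}

\begin{proof}
Define a finite instance $\bW_N$ as follows. Its variables are the complete
words of length $N$ over $A$. For every relation $R^\bA$ and every complete
word $w$ of length $N$ over $R^\bA$ it has the constraint
$(\pr_1(w),\dots,\pr_k(w))$.

Words that occur in a common constraint have the same sequence of ranks. So
$\bW_N$ is a disjoint union of parts, one for each such sequence
$(r_1,\dots,r_N)$. Consider one part, and let $Z^n_u$ be the set in the $n$th
letter of the word $u$. Each $Z^n$ is a family. We have $Z^n\sse D^{r_n}$ by
induction on $r_n$. Indeed, if $r_n=r+1$ and $a\in Z^n_u$, then by completeness
there is $n'$ with $r_{n'}=r$ and $Z^{n'}_u=\{a\}$. Since some $r_n$ equals
$L$, the part survives $L$ rounds. Hence $\bW_N$ has a solution $g_N$.

Let $m$ be an upper bound on the number of letters over $A$ and over each of
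the relations $R^\bA$. View words as maps on their sets of positions. Every
word $u$ of length $N$ is of the form $\red(u)\circ\sigma$ for a unique rigid
surjection $\sigma$. Colour a rigid surjection $\sigma:[N]\to[l]$ by the
function $v\mapsto g_N(v\circ\sigma)$, defined on the words $v\in M_L(A)$ of
length $l$. The number of colours does not depend on $N$. So, for $N$ large,
there is a rigid surjection $\rho:[N]\to[m]$ such that, for complete words $u$
of length $m$ over $A$, the value $g_N(u\circ\rho)$ depends only on $\red(u)$.
Denote this value by $F(\red(u))$.

Every word in $M_L(A)$ or $M_L(R^\bA)$ can be extended to length $m$ by
repeating its last letter. In particular, $F$ is defined on all of $M_L(A)$.
Let $w\in M_L(R^\bA)$, and let $w'$ be its extension. The word $w'\circ\rho$ is
complete, so it gives a constraint of $\bW_N$. Also
$g_N(\pr_i(w')\circ\rho)=F((\pr_i)_*w)$. Thus $F$ is a rule.
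\end{proof}

\subsection{Effective families}

In this subsection the template is arbitrary, and $\bX$ is a nonempty
$\Delta^1_1$ instance that has a Borel solution $h$. The solution $h$ need not
be $\Delta^1_1$. All topological notions refer to the Gandy--Harrington
topology.

A family $Z$ is \emph{effective} if the set $\{(x,a)\mid a\in Z_x\}$ is
$\Delta^1_1$. Put $E^0_x=A$ and
$$
E^{r+1}_x=\{a\mid Z_x=\{a\}\text{ for some effective family }Z\sse E^r\}.
$$
By (F4) and induction on $r$, the relation $a\in E^r_x$ is $\Pi^1_1$.

\begin{lemma}\label{lem:generic}
For every $r$ we have $h(x)\in E^r_x$ for comeager many $x\in X$.
\end{lemma}

\begin{proof}
The case $r=0$ is trivial. Assume the claim for $r$, and fix $a\in A$. The set
$h^{-1}(a)$ is Borel, so it has the Baire property. Hence, up to a meager set,
it is covered by the $\Sigma^1_1$ sets $U\sse X$ in which it is comeager. It
suffices to prove that $a\in E^{r+1}_x$ for every such $U$ and every $x\in U$.

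Put $P_x=E^r_x\cap\{a\}$ for $x\in U$, and $P_x=E^r_x$ otherwise. The relation
$b\notin P_x$ is $\Sigma^1_1$, and $h(x)\in P_x$ for comeager many $x\in X$.

Fix a finite instance $\bT$ with $m$ vertices whose incidence multigraph is a
forest. Let $\Lambda\sse X^m$ be the set of homomorphisms $\lambda:\bT\to\bX$
for which the pattern $(\bT,\lambda)$ has no realization within $P$. There are
finitely many potential realizations, so $\Lambda$ is $\Sigma^1_1$, and hence
open. If $h(\lambda(u))\in P_{\lambda(u)}$ for all $u$, then $h\circ\lambda$ is
a realization within $P$. So $\Lambda$ is meager, by (F3). It follows that
$\Lambda$ is empty.

By Lemma~\ref{lem:patterns}(2), $P^\circ$ is a family. Its definition shows
that the set $J=\{(x,b)\in X\times A\mid b\notin P^\circ_x\}$ is $\Sigma^1_1$.
For $J_1,J_2\sse X\times A$ let $\Phi(J_1,J_2)$ be the conjunction of two
statements:
\begin{itemize}
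\item for every $x\in X$ there is $b$ with $(x,b)\notin J_1$;
\item for every constraint $(x_1,\dots,x_k)\in R^\bX$, every $i$, and every $b$
with $(x_i,b)\in J_2$, there is $(b_1,\dots,b_k)\in R^\bA$ such that $b_i=b$
and $(x_j,b_j)\notin J_1$ for all $j$.
\end{itemize}
This property satisfies the assumptions of (F5), and $\Phi(J_1,J_1^c)$ says
that the complement of $J_1$ is a family. So there is an effective family
$Z\sse P^\circ\sse P$. Then $Z\sse E^r$, and $Z_x=\{a\}$ for all $x\in U$, as
required.
\end{proof}

\begin{lemma}\label{lem:sequence}
For every $L$ there is a uniformly $\Delta^1_1$ sequence
$(r_n,Z^n)_{n\in\omega}$, where each $Z^n$ is a family, such that for every
$x\in X$ the infinite word $w_x=((r_n,Z^n_x))_{n\in\omega}$ is complete.
\end{lemma}

\begin{proof}
Let $K_r\sse\omega$ be the $\Pi^1_1$ set of codes of effective families
contained in $E^r$. Write $Z(c)$ for the family with code $c$. By
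Lemma~\ref{lem:generic} some set $E^{L+1}_x$ is nonempty, and so
$K_L\ne\emptyset$. Let $H_L$ consist of one element of $K_L$.

Suppose that a $\Delta^1_1$ set $H_{r+1}\sse K_{r+1}$ has been chosen. The
triples $(c,x,a)$ with $c\in H_{r+1}$ and $a\in Z(c)_x$ form a $\Delta^1_1$
set. For each of them $a\in E^{r+1}_x$, so there is $c'\in K_r$ with
$Z(c')_x=\{a\}$. By (F4) we can choose $c'$ as a $\Delta^1_1$ function of the
triple. The range of this function is a $\Sigma^1_1$ subset of $K_r$, so it is
contained in a $\Delta^1_1$ set $H_r\sse K_r$.

The required sequence is a $\Delta^1_1$ enumeration, possibly with repetitions,
of the pairs $(r,Z(c))$ with $r\le L$ and $c\in H_r$.
\end{proof}

\begin{theorem}\label{the:easy}
If there is a rule $F:M_L(A)\to A$, then every $\Delta^1_1(p)$ instance of
$\bA$ that has a Borel solution has a $\Delta^1_1(p)$ solution.
\end{theorem}

\begin{proof}
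The argument relativizes, so we omit $p$. Let $\bX$ be such an instance; we may
assume that it is nonempty. We pass to its incidence instance. The new template
has as its universe the disjoint union of $A$ and of the relations $R^\bA$. Its
relations are these parts of the universe, and the graphs of the projections
$\pr_i:R^\bA\to A$. The new instance has a variable with values in $A$ for each
$x\in X$, and a variable with values in $R^\bA$ for each constraint
$c=(x_1,\dots,x_k)\in R^\bX$. The variable $c$ is joined to $x_i$ by the graph
of $\pr_i$. This instance is $\Delta^1_1$, and it has a Borel solution. Every
family $Z$ on it satisfies $Z_c\sse R^\bA$ and $\pr_i(Z_c)=Z_{x_i}$.

Apply Lemma~\ref{lem:sequence} to the incidence instance. We obtain complete
words $w_x$ over $A$ and $w_c$ over $R^\bA$ with $\pr_i(w_c)=w_{x_i}$. Then
$\red(w_c)\in M_L(R^\bA)$ and $(\pr_i)_*\red(w_c)=\red(w_{x_i})$. As $F$ is a
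rule, the map
$$
x\mapsto F(\red(w_x))
$$
satisfies every constraint of $\bX$. The word $\red(w_x)$ is defined from the
sequence $w_x$ by quantification over integers, so this map is $\Delta^1_1$.
\end{proof}

\section{The dichotomy and restricted types}

\subsection{Proof of Theorems~\ref{the:dichotomy} and~\ref{the:main}}

Condition (c) implies (d) by Proposition~\ref{pro:ramsey} and
Lemma~\ref{lem:rule}. Condition (d) implies (b) by Lemma~\ref{lem:rule} and
Theorem~\ref{the:easy}. If (b) holds, then a code $p$ belongs to $\BCSP(\bA)$
if and only if the instance it codes has a $\Delta^1_1(p)$ solution. By (F4)
this is a $\Pi^1_1$ condition on $p$, so (a) holds. Condition (a) implies (e)
by Theorem~\ref{the:hard}, since a $\bSi$-complete set is not $\bPi$. Finally,
(e) implies (c) by Proposition~\ref{pro:rounds-switch}. If the conditions
fail, Theorem~\ref{the:hard} applies. This proves Theorem~\ref{the:main} and
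the dichotomy in Theorem~\ref{the:dichotomy}.

To decide which case holds, run two searches in parallel. The first looks for a
number $L$ and a rule $F:M_L(A)\to A$. The second looks for a switch in
$\bA^*$, given by the set $B$ and by finite instances defining $C$, $R$ and
$Q$. Every candidate can be checked in finite time, and by
Theorem~\ref{the:main} exactly one of the searches succeeds.
\hfill$\Box$

\subsection{Proof of Theorem~\ref{the:types}}

(1) An instance that survives one round has a family. For a template of
width~1 this means that it has a solution, so (c) holds with $L=1$.

Suppose that $\bA$ has an $(n+1)$-ary near-unanimity polymorphism, and assume
first that its relations are binary. We use the following theorem of Dalmau et
al.\ \cite[Section~5]{DKKMMO}. Suppose that every variable $x$ has nonempty
sets $P^1_x\sse\dots\sse P^{|A|+1}_x=A$ with this property: for all
$\ell\le|A|$, all $a\in P^\ell_x$, and all tree patterns $q,q'$ from $x$ to $x$
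that are concatenations of trees with at most $n$ leaves, there is $j$ such
that the concatenation $j(q+q')+q$ has a realization within $P^{\ell+1}$ with
the value $a$ at both ends. Then the instance has a solution. If an instance
survives $|A|$ rounds, then by Lemma~\ref{lem:patterns}(1) the sets
$P^\ell_x=D^{|A|+1-\ell}_x$ have this property. So (c) holds with $L=|A|$.

Now let the relations of $\bA$ have arities at most $k$. Consider the template
on $A^k$ whose relations are all the binary relations invariant under the
coordinatewise action of the near-unanimity operation. It satisfies (c), and
hence (d). It pp-interprets $\bA$ by the first projection, since a constraint
can be expressed through an additional variable that holds its tuple. Height~1
identities are preserved by pp-interpretations \cite{BOP}, so $\bA$ satisfies
(d).

Finally, a smooth idempotent algebra with majority edges only has an edge term
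and generates a congruence meet-semidistributive variety \cite{Bul20}. An edge
term implies congruence modularity, so the variety is congruence distributive.
A congruence distributive variety with an edge term has a near-unanimity term
\cite{BIMMVW}.

\smallskip
(2) This follows from Lemma~\ref{lem:affine-switch} and
Theorem~\ref{the:hard}.

\smallskip
(3) The templates $\bH_2$ and $\bH_3$ of Example~\ref{exa:hard} have switches,
so their Borel CSPs are $\bSi$-complete. It remains to find their
polymorphisms.

For $\bH_2$ define a ternary operation as follows. It returns $*$ if all the
arguments are $*$. Otherwise it returns the most frequent value among the
arguments different from $*$, a tie being resolved in favour of the first such
argument. For $\bH_3$ take the commutative idempotent binary operation that has
$*$ as its identity element and satisfies $u\cdot(u+1)=u+1$ for
$u\in\mathbb Z_3$.

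Both operations return $*$ only when all their arguments are $*$. Both commute
with the permutation that fixes $*$ and adds $1$ to the other elements. These
two properties imply that they preserve $Q$. In both algebras every 2-element
subset is a subuniverse. In the first algebra $\{*,0\}$ and $\{*,1\}$ are
semilattice edges, and $\{0,1\}$ is a majority edge. In the second all the
edges are semilattice. By the Bounded Width Theorem \cite{BK14,Bul20}, both
templates have bounded width.
\hfill$\Box$

\medskip
Three elements are needed in part (3). A 2-element core of bounded width has a
semilattice or a majority polymorphism, and so is covered by part (1). We do
not know whether, for templates in which equality is not definable, the
hardness in Theorem~\ref{the:main} always holds for instances of bounded
degree.

\begin{thebibliography}{99}

\bibitem{AK} S.~Adams and A.~S.~Kechris. Linear algebraic groups and countable
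Borel equivalence relations. \emph{J. Amer. Math. Soc.}, 13, 2000.

\bibitem{BBKO} L.~Barto, J.~Bul\'{\i}n, A.~Krokhin, and J.~Opr\v sal. Algebraic
approach to promise constraint satisfaction. \emph{J. ACM}, 68, 2021.

\bibitem{BK14} L.~Barto and M.~Kozik. Constraint satisfaction problems solvable
by local consistency methods. \emph{J. ACM}, 61, 2014.

\bibitem{BK16} L.~Barto and M.~Kozik. Robustly solvable constraint satisfaction
problems. \emph{SIAM J. Comput.}, 45, 2016. arXiv:1512.01157.

\bibitem{BOP} L.~Barto, J.~Opr\v sal, and M.~Pinsker. The wonderland of
reflections. \emph{Israel J. Math.}, 223, 2018.

\bibitem{BIMMVW} J.~Berman, P.~Idziak, P.~Markovi\'c, R.~McKenzie,
M.~Valeriote, and R.~Willard. Varieties with few subalgebras of powers.
\emph{Trans. Amer. Math. Soc.}, 362, 2010.

\bibitem{BP} M.~Bodirsky and M.~Pinsker. Canonical functions: a proof via
topological dynamics. \emph{Contrib. Discrete Math.}, 16, 2021.

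\bibitem{Bul17} A.~A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In
\emph{FOCS}, 2017.

\bibitem{Bul20} A.~A.~Bulatov. Graphs of relational structures: restricted
types. arXiv preprint, June 2020.

\bibitem{CDG} H.~Chen, V.~Dalmau, and B.~Gru{\ss}ien. Arc consistency and
friends. \emph{J. Logic Comput.}, 23, 2013.

\bibitem{DKKMMO} V.~Dalmau, M.~Kozik, A.~Krokhin, K.~Makarychev,
Y.~Makarychev, and J.~Opr\v sal. Robust algorithms with polynomial loss for
near-unanimity CSPs. \emph{SIAM J. Comput.}, 48, 2019. arXiv:1607.04787.

\bibitem{DK} V.~Dalmau and A.~Krokhin. Robust satisfiability for CSPs: hardness
and algorithmic results. \emph{ACM Trans. Comput. Theory}, 5, 2013.

\bibitem{FV} T.~Feder and M.~Y.~Vardi. The computational structure of monotone
monadic SNP and constraint satisfaction: a study through Datalog and group
theory. \emph{SIAM J. Comput.}, 28, 1998.

\bibitem{GR} R.~L.~Graham and B.~L.~Rothschild. Ramsey's theorem for
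$n$-parameter sets. \emph{Trans. Amer. Math. Soc.}, 159, 1971.

\bibitem{GV} J.~Greb\'{\i}k and Z.~Vidny\'anszky. Complexity of linear
equations and infinite gadgets. arXiv preprint, 2025.

\bibitem{HKL} L.~Harrington, A.~S.~Kechris, and A.~Louveau. A Glimm--Effros
dichotomy for Borel equivalence relations. \emph{J. Amer. Math. Soc.}, 3, 1990.

\bibitem{HMS} L.~Harrington, D.~Marker, and S.~Shelah. Borel orderings.
\emph{Trans. Amer. Math. Soc.}, 310, 1988.

\bibitem{Kec} A.~S.~Kechris. \emph{Classical Descriptive Set Theory}. Springer,
1995.

\bibitem{KST} A.~S.~Kechris, S.~Solecki, and S.~Todor\v cevi\'c. Borel
chromatic numbers. \emph{Adv. Math.}, 141, 1999.

\bibitem{Koz} M.~Kozik. Weak consistency notions for all the CSPs of bounded
width. In \emph{LICS}, 2016. arXiv:1605.00565.

\bibitem{Mos} Y.~N.~Moschovakis. \emph{Descriptive Set Theory}, second edition.
American Mathematical Society, 2009.

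\bibitem{Tho} R.~Thornton. An algebraic approach to Borel CSPs. arXiv preprint,
2022.

\bibitem{TV} S.~Todor\v cevi\'c and Z.~Vidny\'anszky. A complexity problem for
Borel graphs. \emph{Invent. Math.}, 226, 2021.

\bibitem{Zhuk} D.~Zhuk. A proof of the CSP dichotomy conjecture.
\emph{J. ACM}, 67, 2020.

\bibitem{Zhuk25} D.~Zhuk. Singleton algorithms for the constraint satisfaction
problem. arXiv preprint, 2025.

\end{thebibliography}

\end{document}
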